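\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\kb}{\Delta_{KB}}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Hadwiger's covering problem via a reflection identity]
{Elementary bounds for Hadwiger's covering problem via a reflection identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huang, Slomka, Tkocz and Vritsiou used thin-shell estimates to prove that
$O(4^{n}e^{-c\sqrt{n}})$ translates of the interior of a convex body
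$K\subseteq\R^{n}$ suffice to cover $K$, and that
$|K\cap(-K)|\ge2^{-n}e^{c\sqrt{n}}|K|$ when the barycenter of $K$ is the origin.

We give short proofs of stronger forms of both theorems. For the first, we
obtain the bound $\lceil e\,2^{n}n\ln(2n+4)\rceil$ from Fubini's theorem, the
Cauchy--Schwarz inequality and a greedy choice of translates. A bound of this
order was recently proved by Gorodzha. Our argument keeps his $L^{2}$ estimate,
but needs no energy minimization, no fractional covering and no net.

For the second, we add the Pr\'ekopa--Leindler inequality and obtain
$|K\cap(-K)|\ge(16/27)^{n}|K|$. No concentration of measure and no estimate for
the isotropic constant is involved.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hadwiger's covering problem}

Let $K\subseteq\R^{n}$ be a convex body, that is, a compact convex set whose
interior $\inte K$ is non-empty. We write $N(A,B)$ for the least number of
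translates of $B$ whose union contains $A$, and $|A|$ for the volume of $A$.
The following problem goes back to Hadwiger \cite{Had}.

\begin{conjecture*}
Every convex body $K\subseteq\R^{n}$ satisfies $N(K,\inte K)\le2^{n}$.
\end{conjecture*}

The cube shows that $2^{n}$ cannot be lowered. The classical upper bound, of
order $\binom{2n}{n}n\ln n$, comes from the work of Rogers \cite{Rog} and of
Rogers and Shephard \cite{RS}. Huang, Slomka, Tkocz and Vritsiou
\cite[Theorem 1.1]{HSTV} improved it to
\begin{equation}\label{eq:HSTV-cover}
N(K,\inte K)\le c_{1}4^{n}e^{-c_{2}\sqrt{n}}\qquad(n\ge2),
\end{equation}
with universal constants $c_{1},c_{2}>0$. Their proof rests on the thin-shell
theorem of Gu\'edon and E.~Milman \cite{GM} and on fractional covering numbers
\cite{AS,Nas}. Campos, van Hintum, Morris and Tiba \cite{CHMT} replaced the
thin-shell theorem by bounds on the isotropic constant. Together with Klartag and
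Lehec's solution of the slicing problem \cite{KL}, their result gives
$O((4-c)^{n})$.

Recently Gorodzha \cite[Theorem 2]{Gor} reached the optimal exponential rate:
\begin{equation}\label{eq:Gor}
N(K,\inte K)\le2^{n}\bigl(n\ln n+n\ln\ln n+O(n)\bigr).
\end{equation}
His is also the simplest earlier proof of \eqref{eq:HSTV-cover} that we know. He
minimizes an overlap energy over probability measures, using weak-$*$
compactness, and bounds the minimum from below by the Cauchy--Schwarz inequality.
The first variation at the minimizer then produces a fractional covering.
Finally, he constructs a net by a packing argument, and rounds the fractional
covering greedily on this net.

\subsubsection{\textbf{Main result}}

We prove the following by a direct argument, which is given in full in
Sections \ref{sec:conv} and \ref{sec:cover}.

\begin{thm}\label{thm:cover}
Let $n\ge1$, let $K\subseteq\R^{n}$ be a convex body, and let $0<\delta<1$. Then
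\begin{equation}\label{eq:cover}
N(K,\inte K)\le
\left\lceil\left(\frac{2}{1-\delta}\right)^{n}n\ln\left(2+\frac{2}{\delta}\right)\right\rceil .
\end{equation}
In particular, $N(K,\inte K)\le\lceil e\,2^{n}n\ln(2n+4)\rceil$.
\end{thm}

The last quantity is $O(3^{n})$, so \eqref{eq:HSTV-cover} follows with
$c_{2}=\ln(4/3)$. For $n\ge2$, the choice $\delta=1/(1+n\ln n)$ gives the bound
$\lceil2^{n}e^{1/\ln n}\,n\ln(2n\ln n+4)\rceil$, which recovers \eqref{eq:Gor}.

The idea that an $L^{2}$ estimate lets one work with $K+K$ instead of $K-K$ in
this problem is Gorodzha's. Our contribution is to apply that estimate directly
to the set which is still uncovered, rather than to an extremal measure. It then
supplies the next translate at once, so the minimization, the variational
inequality and the fractional covering all disappear. Since we measure the
uncovered set by its volume, the net and the packing argument disappear as well.
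The last step, in which an almost complete covering is completed by slightly
enlarging its members, is an idea of Rogers \cite{Rog}. Like Gorodzha, we use a
large symmetric subset of $K$ for the enlargement.

\subsection{The K\"ovner--Besicovitch measure of symmetry}

The proportion of $K$ occupied by its largest centrally symmetric subset is
\[
\kb(K)=\max_{x\in\R^{n}}\frac{|K\cap(x-K)|}{|K|}.
\]
Stein \cite{Ste} showed by averaging that $\kb(K)\ge2^{-n}$. Call $K$
\emph{centered} if its barycenter is the origin. For such bodies, V.~Milman and
Pajor \cite{MP} proved that the ratio is at least $2^{-n}$ already at $x=0$. The
second main theorem of Huang, Slomka, Tkocz and Vritsiou
\cite[Theorem 1.3]{HSTV}, from which they derive \eqref{eq:HSTV-cover}, states
that centered bodies satisfy
\begin{equation}\label{eq:HSTV-sym}
\kb(K)\ge\frac{|K\cap(-K)|}{|K|}\ge2^{-n}e^{c\sqrt{n}}
\end{equation}
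with a universal $c>0$. In \cite{CHMT} the factor $e^{c\sqrt{n}}$ was replaced by
$\exp(2^{-16}n/L_{K}^{2})$, where $L_{K}$ is the isotropic constant. This is an
exponential gain by \cite{KL}. The paper \cite{Gor} does not treat
\eqref{eq:HSTV-sym}, and the earlier proofs known to us all require either a
thin-shell estimate or a non-trivial bound on $L_{K}$.

\subsubsection{\textbf{An explicit lower bound}}

Theorem \ref{thm:cover} does not depend on \eqref{eq:HSTV-sym}, but the identity
behind it yields a short proof of \eqref{eq:HSTV-sym} too.

\begin{thm}\label{thm:sym}
Let $n\ge1$ and let $K\subseteq\R^{n}$ be a centered convex body. Then
\[
\kb(K)\ge\frac{|K\cap(-K)|}{|K|}\ge\left(\frac{16}{27}\right)^{n}.
\]
\end{thm}

This contains \eqref{eq:HSTV-sym} with $c=\ln(32/27)$, and with $n$ in place of
$\sqrt{n}$. To our knowledge the bound is new. Beyond elementary facts about
convexity and integration, its proof uses only the Pr\'ekopa--Leindler
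inequality.

\medskip

Section \ref{sec:conv} contains the identity on which both theorems rest. We
prove Theorem \ref{thm:cover} in Section \ref{sec:cover} and Theorem
\ref{thm:sym} in Section \ref{sec:bary}. Section \ref{sec:remarks} records some
consequences and a question.

\section{Bounding the convolution of two sets}\label{sec:conv}

Integrals are over $\R^{n}$ unless a domain is shown. We write
$(u*v)(x)=\int u(a)v(x-a)\dd a$ and $\check{v}(x)=v(-x)$, and $\one_{A}$ is the
indicator function of $A$. The two lemmas below are continuous versions of
standard facts about the additive energy of finite sets \cite[Section 2.3]{TV};
compare also the proof of \cite[Proposition 1]{Gor}.

\begin{lem}[Reflection identity]\label{lem:reflect}
For measurable $u,v:\R^{n}\to[0,\infty)$,
\[
\int(u*v)^{2}=\int(u*\check{v})^{2}.
\]
\end{lem}

\begin{proof}
By Fubini's theorem for non-negative functions,
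\[
\int(u*v)^{2}=\iint u(a)u(b)\left(\int v(x-a)v(x-b)\dd x\right)\dd a\dd b.
\]
The substitution $x\mapsto a+b-x$ turns the inner integrand into
$\check{v}(x-b)\check{v}(x-a)$.
\end{proof}

\begin{lem}\label{lem:translate}
Let $A,B,C\subseteq\R^{n}$ be bounded measurable sets with $A+B\subseteq C$ and
$|C|>0$. For each choice of sign there is a point $x\in\R^{n}$ such that
\[
|A\cap(x\pm B)|\ge\frac{|A||B|}{|C|}.
\]
\end{lem}

\begin{proof}
We may assume that $m=|A||B|$ is positive. Put $f_{\pm}(x)=|A\cap(x\pm B)|$, so
that $f_{\pm}=\one_{A}*\one_{\mp B}$. Both functions have integral $m$, and
$f_{-}$ vanishes outside $C$. By Lemma \ref{lem:reflect} and the Cauchy--Schwarz
inequality,
\[
\int f_{\pm}^{2}=\int_{C}f_{-}^{2}\ge\frac{m^{2}}{|C|}=\frac{m}{|C|}\int f_{\pm}.
\]
Hence $f_{\pm}$ cannot be smaller than $m/|C|$ everywhere.
\end{proof}

\section{A greedy bound for Hadwiger's covering problem}\label{sec:cover}

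We use Lemma \ref{lem:translate} once with the minus sign, to choose the origin,
and then repeatedly with the plus sign, to choose the translates.

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Lemma \ref{lem:translate} with $A=B=K$ and $C=2K$ gives a point $x$ with
$|K\cap(x-K)|\ge2^{-n}|K|$. Replacing $K$ by $K-x/2$, we may assume that
$S=K\cap(-K)$ has volume at least $2^{-n}|K|$. Set
\[
A_{0}=(1+\delta)K,\qquad B=(1-\delta)\inte K,\qquad
p=\frac{|B|}{|2K|}=\left(\frac{1-\delta}{2}\right)^{n}.
\]

By convexity, $A_{0}+B\subseteq2K$. Thus, by Lemma \ref{lem:translate}, every
measurable $A\subseteq A_{0}$ meets some translate of $B$ in volume at least
$p|A|$. We can therefore choose $x_{1},x_{2},\dots$ in turn so that the sets
$A_{i}=A_{i-1}\setminus(x_{i}+B)$ satisfy $|A_{i}|\le(1-p)|A_{i-1}|$. Let
$N=\lceil p^{-1}n\ln(2+2/\delta)\rceil$ be the right hand side of
\eqref{eq:cover}. Then
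\[
|A_{N}|<e^{-pN}(1+\delta)^{n}|K|\le(\delta/2)^{n}|K|\le|\delta S|.
\]

Now let $y\in K$. The set $y-\delta S$ lies in $K+\delta K=A_{0}$, and its volume
is too large for it to lie in $A_{N}$. So it meets $x_{i}+B$ for some $i\le N$,
and
\[
y\in x_{i}+B+\delta S\subseteq x_{i}+(1-\delta)\inte K+\delta K
\subseteq x_{i}+\inte K.
\]
This proves \eqref{eq:cover}. For the last assertion, take $\delta=1/(n+1)$ and
use $(1+1/n)^{n}\le e$.
\end{proof}

\section{The symmetric intersection at the barycenter}\label{sec:bary}

A function $u:\R^{n}\to[0,\infty)$ is log-concave if
$u((1-\lambda)a+\lambda b)\ge u(a)^{1-\lambda}u(b)^{\lambda}$ for all
$a,b\in\R^{n}$ and $0<\lambda<1$. We need the following classical inequality; see
for instance \cite[Chapter 1]{AGM}.

\begin{thm}[Pr\'ekopa--Leindler]\label{thm:PL}
Let $0<\lambda<1$, and let $F,G,H:\R^{n}\to[0,\infty)$ be integrable functions
with $H((1-\lambda)s+\lambda t)\ge F(s)^{1-\lambda}G(t)^{\lambda}$ for all
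$s,t\in\R^{n}$. Then
\[
\int H\ge\left(\int F\right)^{1-\lambda}\left(\int G\right)^{\lambda}.
\]
\end{thm}

The reflection identity lets us pass from $u*u$, whose maximum is hard to locate,
to $u*\check{u}$, which peaks at the origin. Contracting towards that peak gives
a reverse form of Young's convolution inequality.

\begin{prop}\label{prop:young}
Every bounded integrable log-concave function $u$ on $\R^{n}$ satisfies
\[
\int(u*u)^{2}\ge\left(\frac{16}{27}\right)^{n}\left(\int u^{4/3}\right)^{3}.
\]
\end{prop}

The closest earlier inequality we know is due to Fu and Li
\cite[Proposition 3.1]{FL}. It is stated for R\'enyi entropy of order two, and
amounts to $\int(u*u)^{2}\ge2^{-n}(\int u)^{2}\int u^{2}$. For $u=\one_{K}$ it
gives the constant $2^{-n}$, which is exactly the one we have to beat.

\begin{proof}[Proof of Proposition \ref{prop:young}]
Put $w=u^{4/3}$. Fix $x\in\R^{n}$, and let $H(z)=u(z)u(z-2x/3)$. By
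log-concavity, for all $a,b\in\R^{n}$,
\[
H\left(\frac{a+2b}{3}\right)
=u\left(\frac{a+2b}{3}\right)u\left(\frac{a+2(b-x)}{3}\right)
\ge\bigl(w(a)\,w(b)\,w(b-x)\bigr)^{1/2}.
\]
With $a=3s/2$ and $b=3t/4$, this is the hypothesis of Theorem \ref{thm:PL} for
$\lambda=1/2$ and
\[
F(s)=w(3s/2),\qquad G(t)=w(3t/4)\,w(3t/4-x).
\]
The conclusion $(\int H)^{2}\ge\int F\int G$ reads
\[
\bigl((u*\check{u})(2x/3)\bigr)^{2}
\ge\left(\frac{2}{3}\right)^{n}\left(\int w\right)
\left(\frac{4}{3}\right)^{n}(w*\check{w})(x).
\]
Integrating over $x$, we get
\[
\left(\frac{3}{2}\right)^{n}\int(u*\check{u})^{2}
\ge\left(\frac{8}{9}\right)^{n}\left(\int w\right)^{3},
\]
and Lemma \ref{lem:reflect} finishes the proof.
\end{proof}

Since $\int(\one_{K}*\one_{K})^{2}\le\kb(K)|K|^{3}$, the choice $u=\one_{K}$
already shows that $\kb(K)\ge(16/27)^{n}$. To obtain the bound at the barycenter,
we use the standard device of an exponential tilt, chosen so that the maximum of
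$u*u$ is at the origin.

\begin{proof}[Proof of Theorem \ref{thm:sym}]
The first inequality holds by the definition of $\kb$. For the second, let
\[
f(x)=|K\cap(x-K)|=\int\one_{K}(a)\one_{K}(x-a)\dd a.
\]
The integrand is log-concave in $(a,x)$, so $f$ is log-concave by Theorem
\ref{thm:PL}. Also, $f$ is positive near the origin, because the barycenter is an
interior point of $K$. The concave function $\ln f$ therefore has a supporting
affine function at $0$. In other words, there is a linear functional $\ell$ such
that
\[
e^{\ell(x)}f(x)\le f(0)\qquad\text{for all }x\in\R^{n}.
\]

Let $u=e^{\ell}\one_{K}$ and $Z(t)=\int_{K}e^{t\ell}$. Then $u$ is log-concave and
$u*u=e^{\ell}f\le f(0)$. By Proposition \ref{prop:young},
\[
f(0)\,Z(1)^{2}=f(0)\int u*u\ge\int(u*u)^{2}
\ge\left(\frac{16}{27}\right)^{n}Z(4/3)^{3}.
\]
The function $Z$ is convex, and $Z'(0)=\int_{K}\ell=0$ since $K$ is centered.
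Hence $Z(4/3)\ge Z(1)\ge Z(0)=|K|$, and we conclude that
$|K\cap(-K)|=f(0)\ge(16/27)^{n}|K|$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

For bodies that are $\psi_{2}$ with constant $b_{2}$, Theorem 1.2 and Corollary
1.4 of \cite{HSTV} replace $\sqrt{n}$ by $b_{2}^{-2}n$ in \eqref{eq:HSTV-cover}
and \eqref{eq:HSTV-sym}. The definition of $b_{2}$ used there, applied to second
moments, forces $b_{2}^{-2}\le2$. These two results therefore also follow from
Theorems \ref{thm:cover} and \ref{thm:sym} above.

The application to the geometry of numbers in \cite[Section 6]{HSTV} carries over
as well. If $K$ is centered and $\inte K\cap\Z^{n}=\{0\}$, then
$|K\cap(-K)|\le2^{n}$ by Minkowski's convex body theorem, and so
$|K|\le(27/8)^{n}$.

\medskip

The minimizing measure has a second role in \cite{Gor}. It is used there to show
that parallelotopes are the only bodies whose fractional illumination number
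equals $2^{n}$. Our argument does not address that equality case.

\medskip

The constant in Proposition \ref{prop:young} is best possible. Indeed, for
$u(x)=e^{-(x_{1}+\dots+x_{n})}\one_{[0,\infty)^{n}}(x)$ we have
$(u*u)(x)=x_{1}\cdots x_{n}\,u(x)$, and both sides equal $4^{-n}$. We do not
expect Theorem \ref{thm:sym} to be sharp: the conjectured extremal body is the
simplex, for which the ratio is of order $(2/e)^{n}$ (see
\cite[Section 1.2]{HSTV}). The same function $u$ gives equality in the following
inequality, which we leave open.

\begin{question}
Does every bounded integrable log-concave function $u$ on $\R^{n}$ satisfy
$\|u*u\|_{\infty}\ge(2/e)^{n}\int u^{2}$?
\end{question}

A positive answer, applied to the tilted function of Section \ref{sec:bary},
would give $|K\cap(-K)|\ge(2/e)^{n}Z(2)\ge(2/e)^{n}|K|$ for every centered $K$.

\end{document}
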